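# Ricci flow and lower bounds on the sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the first variation of the sectional curvature under the Ricci flow along the soul of an open nonnegatively curved manifold. The formula gives a quantitative form of Ni's splitting theorem which needs no curvature bound and uses the flow only to first order along the soul. As an application we show that in every dimension $n\ge4$, every closed manifold of positive sectional curvature carries a positively curved metric which acquires negative curvature under the Ricci flow. In fact no lower bound survives. There are metrics on $S^n$ with sectional curvature at least $1$, arbitrarily $C^0$-close to the round metric, which develop arbitrarily negative curvature in an arbitrarily short time. The corresponding statements hold for the Ricci curvature and for all intermediate Ricci curvatures.

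## §0 Introduction

Most geometric applications of the Ricci flow begin with a lower curvature bound that the flow respects. Hamilton showed that nonnegative sectional and Ricci curvature are preserved on closed three-manifolds [H1], and that a nonnegative curvature operator is preserved in all dimensions [H2]. On noncollapsed manifolds even negative lower bounds persist for a definite time, up to a controlled factor. This is due to Simon [Si2] in dimension three, and to Bamler, Cabezas-Rivas and Wilking [BCW] for the curvature operator and several related conditions.

The sectional curvature behaves differently when $n\ge4$. Ni [N] proved that a simply connected open manifold splits along its soul if it carries a complete Ricci flow of bounded nonnegative sectional curvature. He deduced the first examples on which nonnegativity is lost. Bettiol and Krishnan [BK1] gave closed examples in all dimensions $n\geq 4$. Loss of *positive* sectional curvature was found in dimensions $6$, $12$, $24$ [BW, ChW, AN], in dimension $4$ [BK2], and in dimensions $7$ and $13$ [GZ2]. According to [DGZ], these are the only dimensions in which examples were known. All these examples are homogeneous or of cohomogeneity one, and homogeneous metrics on spheres never lose positivity [DGZ]. For examples concerning the Ricci and intermediate Ricci curvatures, see [Ma, GZ1].

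In this paper we strengthen both the splitting theorem and the examples. We show that on any soul the mixed sectional curvatures decrease, on average, at a rate given exactly by the $L^2$ norm of the normal curvature. The resulting splitting theorem, Theorem 2.1, requires neither bounded curvature nor completeness of the flow. It also replaces nonnegative sectional curvature at positive times by a weaker condition along the soul. Splitting theorems under pointwise assumptions on the curvature tensor were obtained by Cabezas-Rivas and Wilking [CW] and by Guijarro and Walschap [GW]. As in those papers, our last step is a theorem of Strake [St].

Since the variation formula is local, it can be used on other manifolds, and this leads to our main result, Theorem 3.1. Let $g$ be *any* complete metric of bounded curvature in dimension $n\ge4$. We change $g$ inside an arbitrarily small ball, by an arbitrarily $C^0$-small amount, and lower the pointwise minimum of the sectional curvature by at most $\varepsilon$. At a prescribed small time $t$, the flow of the new metric has sectional curvature at most $-c/t$ somewhere, with $c>0$ independent of $t$. Thus positivity is lost in every dimension $n\ge 4$, on every closed manifold which admits it. Moreover, the estimates of [BCW] have no analogue for the sectional or Ricci curvature, even near the round sphere.

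The difficulty is to insert a model with flat planes into a given manifold without creating negative curvature through the cut-off. We do this at the tip of a very flat cone, whose curvature absorbs the error. The cone is the graph of a convex function, a device used for doubling convex sets in [CW] and the work cited there. Related local deformation results are in [BH]. The idea of perturbing a metric which loses nonnegativity instantly into a positively curved one is taken from [BK2].

## §1 Variation of the curvature along a soul

Our sign convention is that $R(x,y,y,x)=\langle R(x,y)y,x\rangle$ is the sectional curvature of an orthonormal pair. For $1\le k\le n-1$, a *$k$-frame* at $p$ is an orthonormal family $E=(v,e_1,\dots,e_k)$ in $T_pM$. Put
$$
F(E)=\frac1k\sum_{i=1}^kR(v,e_i,e_i,v),\qquad K_k(g)(p)=\min_E F(E).
$$
Then $K_1\le K_2\le\dots\le K_{n-1}$. Here $K_1$ is the least sectional curvature and $(n-1)K_{n-1}$ is the least Ricci curvature. The condition $K_k>0$ is the one usually written $\mathrm{Ric}_k>0$.

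Let $g(t)$ be a smooth family of metrics near $p$ with
$$
g(0)=g,\qquad \partial_tg(0)=-2\,\mathrm{Ric}(g). \tag{1.1}
$$
Move each vector of $E$ by $\dot e=-\frac12g^{-1}\dot g\,e$, so that the frame stays orthonormal. Let $F_E(t)$ be the resulting value of $F$, and set
$$
D(E)=F_E'(0).
$$
This number depends only on $E$ and the $4$-jet of $g$ at $p$, and does so smoothly. Clearly $D(E)=\frac1k\sum_iD(v,e_i)$ and $D(v,e)=D(e,v)$. We start with a classical formula.

**Lemma 1.1.** *Let $\Sigma$ be a flat totally geodesic surface with Euclidean coordinates $(s,r)$, and put $X=\partial_s$, $V=\partial_r$. Then*
$$
D(X,V)=\partial_s^2\,\mathrm{Ric}(V,V)+\partial_r^2\,\mathrm{Ric}(X,X)-2\,\partial_s\partial_r\,\mathrm{Ric}(X,V).
$$

*Proof.* The fields $X,V$ are parallel along $\Sigma$, so
$$
R(X,V)V=R(V,X)X=0. \tag{1.2}
$$
Hence the motion of the frame does not contribute to $D(X,V)$. The second fundamental form of $\Sigma$ in $g(t)$ is $O(t)$. By the Gauss equation, $D(X,V)$ is therefore the derivative of the intrinsic curvature of $\Sigma$. The Gauss curvature of $\delta+t\,q$ has derivative $\partial_s\partial_rq_{sr}-\frac12\partial_s^2q_{rr}-\frac12\partial_r^2q_{ss}$ at $t=0$. Take $q=-2\,\mathrm{Ric}|_\Sigma$. ∎

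Now let $(M,g)$ be complete and noncompact with $K_1\ge0$. By [CG] it has a soul $S$. This is a closed totally geodesic submanifold whose normal bundle is diffeomorphic to $M$. Suppose that $S$ has dimension $l\ge1$ and codimension $m$. We write $e_i$ and $\nu_\alpha$ for orthonormal tangent and normal frames, and $R^\perp$ for the curvature of the normal connection. We use two facts from Perelman's theorem [P].

**(P1)** If $\gamma$ is a unit speed geodesic of $S$ and $\nu$ is a parallel unit normal field along $\gamma$, then $(s,r)\mapsto\exp_{\gamma(s)}(r\nu(s))$ is a totally geodesic isometric immersion of a flat strip.

**(P2)** The projection $\pi$ of a tubular neighborhood of $S$ onto $S$ is a Riemannian submersion.

Fix a strip as in (P1), with coordinate fields $X,V$, and put $f(s)=\mathrm{Ric}(\nu(s),\nu(s))$.

**Lemma 1.2.** *At $r=0$,*
$$
\partial_r\,\mathrm{Ric}(X,V)=\tfrac12f', \tag{1.3}
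$$
$$
\partial_r^2\,\mathrm{Ric}(X,X)=\tfrac13f''-\sum_j|R^\perp(\gamma',e_j)\nu|^2. \tag{1.4}
$$

*Proof.* Mixed planes along $S$ are flat by (P1). Hence $f=\sum_\alpha R(\nu_\alpha,\nu,\nu,\nu_\alpha)$, where we take the $\nu_\alpha$ parallel along $\gamma$.

Differentiating (1.2) in $r$ shows that, for all tangent $x$ and normal $v$,
$$
(\nabla_vR)(x,v,v,\cdot)=0,\qquad(\nabla_vR)(v,x,x,\cdot)=0. \tag{1.5}
$$
Let $u$ be normal. Differentiate the identity $(\nabla_vR)(x,v,v,u)=0$ with respect to $v$ in the direction $u$. This gives $(\nabla_uR)(x,v,v,u)=(\nabla_vR)(x,u,u,v)$. The second Bianchi identity then yields
$$
(\nabla_xR)(v,u,u,v)=(\nabla_vR)(x,u,u,v)+(\nabla_uR)(x,v,v,u)=2(\nabla_vR)(x,u,u,v).
$$
Take $x=\gamma'$, $v=\nu$, and sum over $u=\nu_\alpha$. The tangential terms of $(\nabla_v\mathrm{Ric})(x,v)$ vanish by the second identity in (1.5). This proves (1.3).

Since $|X|=|d\pi(X)|=1$, the field $X$ is horizontal for $\pi$. Thus the normal exponential map carries the horizontal distribution of the normal connection to that of $\pi$. Let $A,T$ be the O'Neill tensors of $\pi$, and let $N$ be the trace of the second fundamental form of the fibers. The $s$-curves are horizontal geodesics, so [Be, (9.36c)] reads
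$$
\mathrm{Ric}(X,X)=\mathrm{Ric}_S(\gamma',\gamma')-2|A_X|^2-|TX|^2+\partial_s\langle N,X\rangle. \tag{1.6}
$$
Here $|A_X|^2=\sum_j|A_XX_j|^2$ and $|TX|^2=\sum_{\alpha,\beta}\langle T_{U_\alpha}U_\beta,X\rangle^2$, for orthonormal horizontal and vertical frames $X_j$ and $U_\alpha$.

At a normal vector $w$, the bracket of the horizontal lifts of two fields $Y,Z$ on $S$ has vertical part $-R^\perp(Y,Z)w$. The tensor $A$ is half of this, so
$$
|A_X|^2=\frac{r^2}{4}\sum_j|R^\perp(\gamma',e_j)\nu|^2+O(r^3).
$$
In the coordinates $w=\sum w^\alpha\nu_\alpha(s)$, the fiber over $\gamma(s)$ has metric
$$
q_{\alpha\beta}(s,w)=\delta_{\alpha\beta}-\tfrac13R(\nu_\alpha,w,w,\nu_\beta)+O(|w|^3).
$$
Its second fundamental form in the direction $X$ is $-\frac12\partial_sq_{\alpha\beta}$. Therefore
$$
|TX|^2=O(r^4),\qquad\langle N,X\rangle=\frac{r^2}{6}f'+O(r^3).
$$
All remainders are smooth in $(s,r)$. Substituting in (1.6) gives (1.4). ∎

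**Theorem 1.1.** *For unit vectors $x$ tangent and $v$ normal to the soul,*
$$
D(x,v)=\tfrac13(\nabla^2_{x,x}\mathrm{Ric})(v,v)-\sum_j|R^\perp(x,e_j)v|^2. \tag{1.7}
$$
*Consequently, with $|R^\perp|^2=\sum_{i,j,\alpha}|R^\perp(e_i,e_j)\nu_\alpha|^2$,*
$$
\int_S\sum_{i,\alpha}D(e_i,\nu_\alpha)=-\int_S|R^\perp|^2. \tag{1.8}
$$

*Proof.* By Lemmas 1.1 and 1.2,
$$
D(\gamma',\nu)=f''+\Big(\tfrac13f''-\sum_j|R^\perp(\gamma',e_j)\nu|^2\Big)-f''.
$$
Since $\gamma'$ and $\nu$ are parallel along $\gamma$, this is (1.7). Summing over $x=e_i$ and $v=\nu_\alpha$ turns the first term of (1.7) into $\frac13\Delta_S\big(\sum_\alpha\mathrm{Ric}(\nu_\alpha,\nu_\alpha)\big)$, which has integral zero. ∎

**Remark 1.1.** For Grove–Ziller metrics in dimension four, the negativity of $D$ near a singular orbit was computed in [BK1]. It is observed there that the planes in question are tangent to Perelman's strips. Theorem 1.1 needs no symmetry.

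## §2 A splitting theorem and its applications

We use the following theorem of Strake [St]. If the normal holonomy group of the soul $S$ is trivial, then $M$ is isometric to $S\times M_1$, where $M_1$ is diffeomorphic to $\mathbb R^m$.

**Theorem 2.1.** *Let $(M^n,g)$ be complete and noncompact with nonnegative sectional curvature. Let $S$ be a soul of dimension $l\ge1$ and codimension $m$, and put $j=\max(l,m)\ge n/2$. Let $g(t)$ be any smooth family of metrics on a neighborhood of $S$ satisfying (1.1). Then, as $t\downarrow0$,*
$$
\min_SK_j(g(t))\le-\mu t+O(t^2),\qquad \mu=\frac1{lm\operatorname{vol}(S)}\int_S|R^\perp|^2. \tag{2.1}
$$
*In particular, suppose that*
$$
\limsup_{t\downarrow0}\;t^{-1}\min_SK_j(g(t))\ge0.
$$
*Then the normal bundle of $S$ is flat. If $M$ is also simply connected, then $(M,g)$ is isometric to $S\times M_1$ with $M_1$ diffeomorphic to $\mathbb R^m$.*

*Proof.* By (1.8) there is a point of $S$ at which $\sum_{i,\alpha}D(e_i,\nu_\alpha)\le-lm\mu$. At this point some $l$-frame $(\nu_\alpha,e_1,\dots,e_l)$ has $D\le-\mu$, and so does some $m$-frame $(e_i,\nu_1,\dots,\nu_m)$. Both frames have $F=0$ at time zero. One of them is a $j$-frame, which proves (2.1).

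The assumption on the upper limit forces $\mu=0$, that is, $R^\perp=0$. If $M$ is simply connected, so is $S$. The normal holonomy is then trivial, and Strake's theorem applies. ∎

When the soul is a point, $M$ is diffeomorphic to $\mathbb R^n$. Applying the theorem at each time therefore gives the following.

**Corollary 2.1.** *Let $g(t)$, $0\le t<T$, be a Ricci flow of complete metrics with nonnegative sectional curvature on a simply connected noncompact manifold. No upper curvature bound is assumed. Then each $(M,g(t))$ is the isometric product of its soul and a manifold diffeomorphic to a Euclidean space.*

**Remark 2.1.** Under bounded curvature, [N, Theorem 2.3] also produces strictly convex exhaustion functions on $M_1$, and a splitting independent of time. We do not claim these two additions without a curvature bound.

Next we obtain the local models for §3. For the rest of the paper,
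$$
n\ge4,\qquad 1\le k\le n-1,\qquad d=\max(k,n-2).
$$

**Lemma 2.1.** *There are a metric $h$ near $0\in\mathbb R^n$ with $K_k(h)\ge0$, and a $d$-frame $E$ at $0$, such that $F(E)=0$ and $D(E)=-\beta<0$.*

*Proof.* Suppose first that $k\le n-2$. Consider the example used in [N], namely $TS^2=(SO(3)\times\mathbb R^2)/SO(2)$ with its nonnegatively curved quotient metric [CG]. Its soul is a two-sphere of self-intersection $\pm2$, so $R^\perp\not\equiv0$. By (1.8) there is a point of the soul, and a unit normal $v$ there, with $D(v,e_1)+D(v,e_2)<0$.

Let $h$ be the product with $\mathbb R^{n-4}$, and complete $(v,e_1,e_2)$ to an $(n-2)$-frame by Euclidean directions $e_3,\dots,e_{n-2}$. Since $h-2t\,\mathrm{Ric}(h)$ is still a product with $\mathbb R^{n-4}$, we have $D(v,e_i)=0$ for $i\ge3$. All planes $v\wedge e_i$ are flat, so this frame has the required properties.

Now let $k=n-1$. Near a pole $o$ of the unit sphere $S^2$, let $\psi$ be the rotationally symmetric solution of $\Delta\psi=\frac14\psi$ with $\psi(o)=1$ (a Legendre function). The function $\omega=\psi\cos(z/2)$ is harmonic near $(o,0)$ in $B=S^2\times\mathbb R$. At $(o,0)$,
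$$
\omega=1,\qquad\nabla\omega=0,\qquad\nabla^2\omega=\operatorname{diag}(\tfrac18,\tfrac18,-\tfrac14).
$$
Take the metric $g_B+\omega^2d\theta^2$ and the unit field $v=\omega^{-1}\partial_\theta$. The warped product formulas give $\mathrm{Ric}(v,\cdot)\equiv0$. They also give, on $TB$,
$$
\mathrm{Ric}=\mathrm{Ric}_B-\nabla^2\omega/\omega,\qquad R(v,\cdot,\cdot,v)=-\nabla^2\omega/\omega.
$$
At the base point $\mathrm{Ric}|_{TB}=\operatorname{diag}(\frac78,\frac78,\frac14)$, so $\mathrm{Ric}\ge0$ nearby.

Since $\mathrm{Ric}(v,\cdot)\equiv0$ and $\nabla v=0$ at the base point, $(\Delta\mathrm{Ric})(v,v)=0$ there. The evolution equation of the Ricci tensor in the moving frame now gives
$$
\frac d{dt}\mathrm{Ric}(v,v)=2\sum_{i,j}R(v,e_i,e_j,v)\,\mathrm{Ric}(e_i,e_j)=2\Big(-\frac7{32}+\frac1{16}\Big)<0 .
$$
Take the product with $\mathbb R^{n-4}$, and let $E$ be any orthonormal basis beginning with $v$. ∎

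## §3 A grafting construction and its applications

Let $(M^n,g)$ be complete with bounded curvature, and fix $p\in M$. By the Ricci flow of such a metric we mean the complete solution of bounded curvature. We need two standard estimates.

**(S1)** [Sh] If $|\mathrm{Rm}|\le\Lambda$ initially, the flow exists on $[0,T_0]$ with $|\mathrm{Rm}|\le C$, where $T_0\in(0,1]$ and $C$ depend only on $n$ and $\Lambda$.

**(S2)** (Lu; see [MT, Theorem 3.29].) Suppose in addition that $|\nabla^i\mathrm{Rm}|\le\Lambda$ for $i\le4$ at time zero on the ball of radius $\frac12$ about $p$. Then $|\nabla^i\mathrm{Rm}|(p,t)\le C(n,\Lambda)$ for $i\le4$ and $t\in[0,T_0]$.

Use normal coordinates $x$ for $g$ at $p$, and put $r=|x|$. Choose $r_0>0$ so small that $\{r\le2r_0\}$ lies in the chart and $r$ is convex there. Write the metric $h$ of Lemma 2.1 in its own normal coordinates at $0$. Fix smooth functions on $[0,\infty)$ as follows.

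- $\chi$ takes values in $[0,1]$, equals $1$ on $[0,2]$, and vanishes on $[3,\infty)$.
- $\zeta$ takes values in $[0,1]$, equals $1$ on $[0,r_0]$, and vanishes on $[2r_0,\infty)$.
- $\varphi_0$ is nondecreasing, constant on $[4,\infty)$, and satisfies $\varphi_0(s)=s$ on $[0,3]$.
- $\varphi_1$ is nondecreasing, constant on $[4,\infty)$, zero on $[0,1]$ and convex on $[0,3]$, with $\varphi_1(2)=1$.

Given small $a,\lambda,\rho>0$ and $\eta\in[0,1]$, put $\varphi=\varphi_1+\eta\varphi_0$ and $w(r)=a\,\zeta(r)\varphi(r/\rho)$. Define
$$
\bar g_{ij}(x)=g_{ij}(x)+\chi(r/\rho)\big(h_{ij}(\lambda x/\rho)-g_{ij}(x)\big),\qquad
\tilde g=\bar g+w(r)^2dr^2. \tag{3.1}
$$
The function $u=\int_0^rw$ is smooth, being a multiple of $r^2$ near $p$, and $\tilde g=\bar g+du\otimes du$. So $\tilde g$ is a smooth metric, equal to $g$ outside $\{r\le2r_0\}$. Constants below may depend on $g,h,r_0$ and the fixed functions, but not on $a,\lambda,\rho,\eta$ unless we say so.

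**Lemma 3.1.** *There are $L\ge1$ and $a_0>0$ such that the following statements hold whenever*
$$
L^2(\lambda^2+\rho^2)\le a^2\le a_0^2. \tag{3.2}
$$

1. *$|\partial^i(\tilde g-g)|\le C_i\,a^2\rho^{-i}$ for all $i\ge0$.*
2. *$K_k(\tilde g)\ge a^2\eta^2/(600\rho^2)$ on $\{r\le3\rho\}$.*
3. *$K_k(\tilde g)\ge K_k(g)-Ca^2$ on $\{r\ge3\rho\}$.*

*Proof.* Since $\lambda,\rho\le a_0$, we may assume that (3.1) is defined, that $4\rho<r_0$, and that $a,\lambda,\rho,w\le1$. Put $y=x/\rho$ and $b=\lambda^2+\rho^2$.

The functions $h_{ij}-\delta_{ij}$ and $g_{ij}-\delta_{ij}$ vanish to second order at the origin. Hence $h_{ij}(\lambda y)-\delta_{ij}$ and $g_{ij}(\rho y)-\delta_{ij}$ are $O(b)$ in every $C^i$ norm on $\{|y|\le3\}$. The components of $w^2dr^2$ are $a^2\zeta(r)^2\Phi_{ij}(y)$, where
$$
\Phi_{ij}(y)=\varphi(|y|)^2\,y_iy_j/|y|^2
$$
is smooth on $\mathbb R^n$ with bounded derivatives of every order. These facts prove (1).

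They also show that the curvature $\bar R$ of $\bar g$ satisfies $|\bar R|\le C_*b/\rho^2$ on $\{r\le3\rho\}$. Choose $L\ge1$ with $L^2\ge600\,C_*$. Then
$$
|\bar R|\le\frac{a^2}{600\rho^2}\le\frac1{64r^2}\qquad\text{on }\{0<r\le3\rho\}. \tag{3.3}
$$

The Gauss lemma identity $\bar g_{ij}x^j=x^i$ holds, because it holds for both metrics being interpolated. Thus $|dr|_{\bar g}=1$, the $\bar g$-gradient of $r^2/2$ is $x^i\partial_i$, and
$$
dr^2+r\bar\nabla^2r=\bar\nabla^2(r^2/2)=\bar g+\tfrac12x^q\partial_q\bar g_{ij}\,dx^idx^j=\bar g+O(b)
$$
on $\{r\le3\rho\}$. After decreasing $a_0$, this gives
$$
\bar\nabla^2r\ge\frac1{2r}(\bar g-dr^2)\qquad\text{on }\{0<r\le3\rho\}. \tag{3.4}
$$

The metric $\tilde g$ is induced on the graph of $u$ in $(M\times\mathbb R,\bar g+dz^2)$. The Gauss equation gives
$$
\tilde R(X,Y,Y,X)=\bar R(X,Y,Y,X)+\frac{\bar\nabla^2u(X,X)\,\bar\nabla^2u(Y,Y)-\bar\nabla^2u(X,Y)^2}{1+w^2}. \tag{3.5}
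$$
Every $\tilde g$-orthonormal frame is the image of a $\bar g$-orthonormal frame under the map which multiplies the radial component by $(1+w^2)^{-1/2}$. This map is a contraction within $w^2/2$ of the identity. It therefore changes each term $\bar R(v,e_i,e_i,v)$ by at most $2w^2|\bar R|$. Also, a $\tilde g$-orthonormal pair satisfies $|X\wedge Y|^2_{\bar g}\ge(1+w^2)^{-1}$. So, wherever $\bar\nabla^2u\ge\sigma\bar g$ with $\sigma\ge0$, equation (3.5) and $w\le1$ imply
$$
K_k(\tilde g)\ge K_k(\bar g)-2w^2|\bar R|+\sigma^2/4. \tag{3.6}
$$

On $(0,3\rho]$ the function $w$ is convex with $w(0)=0$, so $w'\ge w/r$. By (3.4),
$$
\bar\nabla^2u=w'dr^2+w\bar\nabla^2r\ge\frac w{2r}\,\bar g.
$$
Combining (3.3) and (3.6), we get
$$
K_k(\tilde g)\ge K_k(\bar g)+\frac{w^2}{32r^2}\qquad\text{on }\{0<r\le3\rho\}.
$$
For $r\le2\rho$, the metric $\bar g$ is a rescaling of $h$, so $K_k(\bar g)\ge0$. There we also have $w/r\ge a\eta/\rho$. For $2\rho\le r\le3\rho$ we have $w\ge a$, and (3.3) gives
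$$
K_k(\tilde g)\ge\Big(\frac1{288}-\frac1{600}\Big)\frac{a^2}{\rho^2}\ge\frac{a^2}{600\rho^2}.
$$
This proves (2), the point $p$ being covered by continuity.

On $\{3\rho\le r\le r_0\}$ we have $\bar g=g$, $w'\ge0$ and $\nabla^2r\ge0$. So (3.6) applies with $\sigma=0$ and gives (3) there. On $\{r_0\le r\le2r_0\}$ the factor $\varphi(r/\rho)$ is constant, so $\tilde g-g=O(a^2)$ in $C^2$. This gives (3) there too. Elsewhere $\tilde g=g$. ∎

**Lemma 3.2.** *For each $\lambda$ there are $t_0,c_0>0$ and $\eta_0\in(0,1]$, independent of $a$ and $\rho$, with $t_0\le1$ and the following property. If (3.2) holds, the Ricci flow $\tilde g(t)$ of $\tilde g$ exists on $[0,t_0\rho^2]$, and:*

1. *if $\eta=\eta_0$, then $K_d(\tilde g(t_0\rho^2))(p)\le-c_0\rho^{-2}$;*
2. *if $\eta=0$, then $K_d(\tilde g(t))(p)<0$ for all $t\in(0,t_0\rho^2]$.*

*Proof.* Put $\hat g=\rho^{-2}\tilde g$. In the coordinates $y=x/\rho$, its components are uniformly positive definite on $\{|y|\le2r_0/\rho\}$. By Lemma 3.1(1), their derivatives of every order are uniformly bounded there. Outside this set $\hat g=\rho^{-2}g$. Hence (S1) and (S2) apply to $\hat g$ with a uniform $\Lambda$.

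On $\{|y|\le1\}$,
$$
\hat g=h_{ij}(\lambda y)\,dy^idy^j+a^2\eta^2\Big(\sum_iy^idy^i\Big)^2 .
$$
The frame $E$ of Lemma 2.1, read in these coordinates, is $\hat g$-orthonormal at $p$. The first summand is isometric to $\lambda^{-2}h$, and for it $F(E)=0$ and $D(E)=-\beta\lambda^4$. The second summand changes the $4$-jet at $p$ by $O(\eta^2)$. So along the flow of $\hat g$,
$$
F_E(0)\le C'\eta^2,\qquad F_E'(0)\le-\beta\lambda^4+C'\eta^2.
$$

In the moving frame, $\partial_t\mathrm{Rm}=\Delta\mathrm{Rm}+\mathrm{Rm}*\mathrm{Rm}$. Differentiating once more expresses $F_E''$ as a universal polynomial in the $\nabla^i\mathrm{Rm}$ with $i\le4$. By (S2), $|F_E''|\le C''$ on $[0,T_0]$.

Put $t_0=\min(T_0,\beta\lambda^4/C'')$. Taylor's formula gives
$$
F_E(t)\le2C'\eta^2-\tfrac12\beta\lambda^4t\qquad(0\le t\le t_0).
$$
Set $c_0=\frac14\beta\lambda^4t_0$, and choose $\eta_0\in(0,1]$ with $2C'\eta_0^2\le c_0$. Both assertions follow on scaling back, since $\tilde g(t)=\rho^2\hat g(t/\rho^2)$. ∎

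We can now prove the main result. The case $k=1$ concerns the sectional curvature, and the case $k=n-1$ the Ricci curvature.

**Theorem 3.1.** *Let $(M^n,g)$ be a complete Riemannian manifold of bounded curvature, with $n\ge4$. Let $1\le k\le n-1$, $d=\max(k,n-2)$, $p\in M$ and $\varepsilon>0$. Then there are $c,\tau>0$ such that, for every $t_*\in(0,\tau)$, there is a smooth metric $\tilde g$ with the following properties.*

1. *$\tilde g=g$ outside $B_g(p,\varepsilon)$, and $(1-\varepsilon)g\le\tilde g\le(1+\varepsilon)g$.*
2. *$K_k(\tilde g)\ge K_k(g)-\varepsilon$ at every point of $M$.*
3. *The Ricci flow of $\tilde g$ exists on $[0,t_*]$, and*
$$
K_k(\tilde g(t_*))(p)\le K_d(\tilde g(t_*))(p)\le-\frac c{t_*}.
$$

*Proof.* Take $2r_0<\varepsilon$. Fix $a\le a_0$ so small that the errors in Lemma 3.1(1), with $i=0$, and in Lemma 3.1(3) are at most $\varepsilon$. Put $\lambda=a/(2L)$. Then (3.2) holds for all $\rho\le\lambda$.

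Let $t_0,c_0,\eta_0$ be given by Lemma 3.2, and take $\eta=\eta_0$ and $\rho=\sqrt{t_*/t_0}$. Choose $\tau$ so small that $t_*<\tau$ implies
$$
\rho\le\lambda\qquad\text{and}\qquad\frac{a^2\eta_0^2}{600\rho^2}\ge\sup_MK_k(g).
$$
Properties (1) and (2) now follow from Lemma 3.1. Property (3) follows from Lemma 3.2(1), with $c=c_0t_0$. ∎

A different choice of parameters keeps the initial curvature bounded and gives convergence in a stronger topology.

**Theorem 3.2.** *Let $(M,g),k,d,p$ be as in Theorem 3.1, and assume that $K_k(g)>0$ everywhere. Then there are smooth metrics $g_i$, equal to $g$ outside a fixed compact set, with the following properties.*

1. *$K_k(g_i)>0$ everywhere, and the curvatures of the $g_i$ are uniformly bounded.*
2. *$g_i\to g$ in $C^{1,\alpha}$ for every $\alpha<1$.*
3. *The Ricci flow of $g_i$ has $K_d(g_i(t_i))(p)<0$ at some time $t_i>0$, where $t_i\to0$.*

*If (1) is weakened to allow $K_k(g_i)\ge0$, then one can arrange that $K_d(g_i(t))(p)<0$ for all sufficiently small $t>0$.*

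*Proof.* Take $\lambda=\rho$ and $a=2L\rho$, and let $\rho\to0$. Then (3.2) holds for small $\rho$. By Lemma 3.1(1), $\|\tilde g-g\|_{C^i}\le C\rho^{2-i}$ for $i=0,1,2$. This bounds the curvature and, by interpolation, gives (2).

The function $K_k(g)$ has a positive minimum on $\{r\le2r_0\}$. So for small $\rho$, parts (2) and (3) of Lemma 3.1 give $K_k(\tilde g)>0$ if $\eta>0$, and $K_k(\tilde g)\ge0$ if $\eta=0$. Now apply Lemma 3.2, with $\eta=\eta_0$ for (3) and with $\eta=0$ for the last assertion. ∎

**Corollary 3.1.** *Let $n\ge4$.*

1. *Every closed $n$-manifold which admits positive sectional curvature carries a positively curved metric whose Ricci flow develops negative sectional curvature. The same holds for each condition $\mathrm{Ric}_k>0$, including positive Ricci curvature.*
2. *For every $\varepsilon>0$ there is a metric on $S^n$ with sectional curvature at least $1$, which is $(1+\varepsilon)$-bi-Lipschitz to the unit round metric, and whose Ricci flow has $K_1\le K_{n-2}<-1/\varepsilon$ at some point and some time $t<\varepsilon$.*
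3. *There are no constants $C,\tau>0$, depending only on $n$ and a lower bound for the volume of unit balls, such that $K_1(g)\ge0$ on a closed manifold implies $K_1(g(t))\ge-C$ for $t\le\tau$. The same is true with the Ricci curvature in place of the sectional curvature.*

*Proof.* Part (1) follows from Theorem 3.2. For (2), apply Theorem 3.1 to the unit sphere, with $k=1$, a much smaller tolerance $\varepsilon'$, and $t_*$ small. Then multiply the metric by $1-\varepsilon'$. Part (3) follows from Theorem 3.1 on the unit sphere, with $k=1$ or $k=n-1$ and $t_*\to0$, because the bi-Lipschitz bound controls the volume of unit balls. ∎

**Remark 3.1.** These results are optimal in three respects.

- Theorem 3.2 fails for $n=3$, by [H1].
- The convergence in Theorem 3.2 cannot be improved to $C^2$. Metrics $C^2$-close to the round one have positive curvature operator, and this condition is preserved [H2].
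- The order $1/t_*$ in Theorem 3.1 is the worst possible. On a closed manifold and for small $\varepsilon$, Simon's estimates [Si1] give $|\mathrm{Rm}|\le C/t$ for a uniform time, for all metrics satisfying (1) of that theorem.

For $k=1$ we do not know whether $d=n-2$ can be replaced by $n-1$ in Theorem 3.1. In dimensions $12$ and $24$ there are homogeneous positively curved metrics which do reach mixed Ricci curvature [BW, AN].
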